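# The round disk is a rotation set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which convex bodies with $C^2$ boundary of positive curvature are rotation sets of torus homeomorphisms. They are exactly those whose tangent line at every rational boundary point has rational slope. In particular, the unit disk is a rotation set, and some other round disks are not.

## 1. Introduction

Let $F:\mathbb R^2\to\mathbb R^2$ lift a homeomorphism of $\mathbb T^2$ isotopic to the identity. Its *rotation set* $\rho(F)$ consists of all limits of sequences $(F^{n_k}(z_k)-z_k)/n_k$ with $n_k\to\infty$. It is compact and convex [MZ1]. Nonwandering maps whose rotation set has interior are the main examples of the strictly toral dynamics of Koropecki and Tal [KT], who showed that $\rho(F)$ describes the diffusion near every point of the chaotic region.

A basic problem is to decide which shapes occur. For sets with interior, the best previous results are these.

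* Kwapisz realized every polygon with rational vertices [K1], and a set with infinitely many extreme points [K2].
* Boyland, de Carvalho and Hall [BCH] realized sets whose rational vertices accumulate on one or two irrational extreme points.
* Le Calvez and Tal [LT] proved that the boundary cannot contain a segment of irrational slope with a rational point in its interior.

All these examples have countably many extreme points. García-Sassi and Tal [GT] record as open whether a rotation set can have uncountably many, and in particular whether the unit disk is a rotation set. We answer both questions and solve the realization problem for all positively curved bodies. Vertical lines count as having rational slope.

**Theorem A.** *Let $K\subset\mathbb R^2$ be a compact convex set whose boundary is a $C^2$ curve of positive curvature. Then $K$ is a rotation set if and only if its tangent line at every point of $\partial K\cap\mathbb Q^2$ has rational slope.*

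The necessity holds without any smoothness. For sets with interior it strengthens the obstruction of [LT].

**Theorem B.** *If $\rho(F)$ has nonempty interior, then every rational point of its boundary lies on a supporting line of rational slope.*

Thus every round disk with rational centre is a rotation set, while the disk of centre $(1,\sqrt2)$ and radius $\sqrt3$ is not. For every body as in Theorem A, almost every translate is a rotation set and a dense set of translates is not. By [GT, Theorem A], each set we realize is also the rotation set of an area-preserving, topologically mixing homeomorphism. We make no claim about diffeomorphisms.

**Idea of the construction.** We obtain $F$ as a uniform limit of time-one maps of smooth flows on $\mathbb T^3$. At each stage there is a polygon $P\subset K$. Each edge of $P$ has a *wall*, a closed surface that the flow can cross in only one direction. This keeps the rotation set inside $P$. Walls of neighbouring edges meet in curves whose asymptotic velocities are the vertices of $P$, and the flow follows these curves outside small balls around triple points.

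Walls for a larger polygon come from positive combinations of the old ones, so the flow has to change only in these balls. The difficulty is convergence, because the curves leaving a triple point diverge. We bend the walls so that these curves run together for a full unit of time.

Realizing vertices by closed orbits goes back to [K1]. The construction also borrows from classical corner cutting, from de Bruijn's multigrids, and from Thurston's jiggling. Theorem B uses the forcing argument of [LT].

Sections 2–5 prove the sufficiency in Theorem A. Section 6 proves Theorem B and can be read independently.

## 2. Systems and the limit

In §§2–5, $K$ is a body as in Theorem A whose tangents at rational boundary points have rational slope. Points of $\mathbb R^3$ are written $x=(z,t)$, and $\hat w=(w,1)$ for $w\in\mathbb R^2$. A covector $\eta$ on $\mathbb R^3$ is also regarded as the affine function $\eta(\hat w)$ on the plane. *Periodic* means invariant under $\mathbb Z^3$. A *potential* for $\eta$ is a smooth function $c$ with $c-\eta$ periodic. We write $\|s\|$ for the distance from a real number $s$ to $\mathbb Z$.

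### 2.1. Lists and cuts

A *list* is a finite cyclic sequence of covectors $(\alpha_j)$, extended periodically to $j\in\mathbb Z$. It is *convex* if $\det(\alpha_i,\alpha_j,\alpha_k)\ge0$ whenever $i,j,k$ are in cyclic order. Equivalently, it obeys the **sign rule**: on the vector $\alpha_i\times\alpha_j$, with $i<j$, the terms between $i$ and $j$ are $\le0$ and all other terms are $\ge0$.

A *cut* of a list is the result of finitely many operations of two kinds: inserting between two consecutive terms a nonnegative combination of them, and deleting a term. Each term $\beta_j$ of a cut is a nonnegative combination of original terms, which form its *support*. Checking one operation at a time gives two facts.

* A cut of a convex list is convex.
* For $i<j$, the vector $\beta_i\times\beta_j$ is a nonnegative combination of vectors $\alpha_k\times\alpha_l$, with $k<l$ in the union of the two supports.

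Multiplying terms by nonnegative numbers is a cut. So is
$$\beta_j=a_j\alpha_{j-1}+a'_j\alpha_j+a''_j\alpha_{j+1},\qquad a_j,a_j',a_j''\ge0,\quad a'_ja'_{j+1}>4a''_ja_{j+1}.\tag{1}$$
To see this, insert $\frac12a'_j\alpha_j+a''_j\alpha_{j+1}$ and then $a_{j+1}\alpha_j+\frac12a'_{j+1}\alpha_{j+1}$ between $\alpha_j$ and $\alpha_{j+1}$. Delete the old terms and add the new ones in pairs.

### 2.2. Systems

For each rational $p\in\partial K$, fix an integer covector $\zeta_p$ that vanishes at $p$ and is positive on $K\setminus\{p\}$. This is where the hypothesis on tangents is used.

A *marked polygon* $(P,Z)$ consists of a finite set $Z\subset\partial K\cap\mathbb Q^2$ and a convex polygon $P$ whose vertices are the points of $Z$ and some interior points of $K$. Its list $(\eta_j)$ consists of covectors defining its edges, nonnegative on $P$ and in counterclockwise order, with two copies of $\zeta_p$ inserted at each $p\in Z$. Breaking the list between each such pair of copies divides it into *blocks*. If $Z=\emptyset$, there is a single cyclic block.

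A pair $i<j$ is *close* if it lies in one block and $j-i\le4$. A *chain* is a triple $i<j<k$ with $(i,j)$ and $(j,k)$ close. We use only polygons so near $K$ that the lines of a close pair are not parallel.

A marked polygon is *snug* if there are points $q_E\in\partial K$, one for each edge $E$, that alternate with the vertices of $P$ as the vertices of a convex polygon. Pushing the unmarked vertices of an inscribed polygon slightly inward gives a snug polygon.

Fix a cone $\mathcal C=\{|z|\le Rt\}$, with $R$ chosen below. A **system** consists of a snug marked polygon, potentials $c_j$ for its list, a smooth periodic vector field $X$ with $dt(X)=1$, and an open periodic set $B$. Writing $V_{ij}=\nabla c_i\times\nabla c_j$, we require:

1. The list $(dc_j)$ is convex at every point.
2. $dc_j(X)\ge0$ everywhere, for all $j$.
3. For each close pair, $V_{ij}\in\mathcal C$ everywhere, and $V_{ij}$ is a multiple of $X$ outside $B$.

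Systems exist. Take a snug polygon near $K$ with $Z=\emptyset$, and put $c_j=\eta_j$, $X=\hat o$ for some $o\in P$, and $B=\mathbb R^3$. Choose $R$ so that condition 3 holds.

A *path* of a system is a continuous curve $(z(t),t)$ that is an integral curve of $X$ on every time interval during which it avoids $B$. A set is *$\gamma$-tight* if any two paths through the same point $(z_0,t_0)$ of its closure stay within $\gamma$ of each other for $|t-t_0|\le1$. If $B$ is $\gamma$-tight then so is $\mathbb R^3$, because two paths through a point agree until they meet $\overline B$.

A second system *refines* the first if $B'\subset B$ and $X'=X$ outside $B$. Its paths are then paths of the first system, so tight sets remain tight.

**Lemma 1.** *Let $g,g'$ be potentials for covectors whose lines meet in a single point $w$. Suppose $\nabla g\times\nabla g'\in\mathcal C\setminus\{0\}$ along a level set of $(g,g')$. Then this level set is the graph of an $R$-Lipschitz function $z(t)$, and $z(t)-tw$ is bounded.*

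*Proof.* On each plane $t=\mathrm{const}$, the map $(g,g')$ is a bounded perturbation of a linear isomorphism, so it has degree $\pm1$. Its Jacobian is positive at every preimage of the given value. Hence there is exactly one preimage. The resulting curve is tangent to $\mathcal C$, and both covectors are bounded along it. ∎

The next proposition is proved in §§3–5.

**Proposition 2.** *For every $\gamma>0$, every system has a refinement in which $\mathbb R^3$ is $\gamma$-tight and the polygon is within Hausdorff distance $\gamma$ of $K$.*

### 2.3. Proof of sufficiency in Theorem A

We use two theorems of Misiurewicz and Ziemian. First, $\rho(F)$ is the set of vectors $\int(F-\mathrm{id})\,d\mu$, where $\mu$ ranges over the invariant probability measures on $\mathbb T^2$ [MZ1]. Second, $F\mapsto\rho(F)$ is continuous, for the uniform and Hausdorff topologies, at every $F$ whose rotation set has interior [MZ2].

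Apply Proposition 2 repeatedly with $\gamma=2^{-k}$. Let $P_k$ be the polygons, and let $F_k$ be the map from time $0$ to time $1$ of the field $X_k$. For $l\ge k$, orbits of $X_l$ are paths of the $k$-th system. Hence $|F_l^{\pm1}-F_k^{\pm1}|\le2^{-k}$. So $F_k$ converges uniformly to a homeomorphism $F$ commuting with $\mathbb Z^2$.

Let $w\in\partial K$, and choose vertices $w_k$ of $P_k$ tending to $w$. By Lemma 1 and condition 3, a regular level curve of two consecutive potentials at $w_k$, in one block, is a path $z(t)$ with asymptotic velocity $w_k$. Tightness gives $|z(n+1)-F(z(n))|\le2^{-k}$. Let $\mu_k$ be a limit of the empirical measures of $(z(n))$ on $\mathbb T^2$. Any limit of the $\mu_k$ is invariant and has rotation vector $w$. Thus $K\subset\rho(F)$.

Condition 2 shows that $\eta_j(F_k^n(z)-z,n)$ is bounded below for $n\ge0$. So $\rho(F_k)\subset P_k\subset K$. Since $\rho(F)$ has interior, continuity gives $\rho(F)\subset K$. ∎

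## 3. Tools for refining a system

### 3.1. Enlarging the polygon

Suppose the list of a marked polygon has potentials $c_j$. For each edge $j$, define $\Phi_j:\mathbb R^3\to\mathbb R^3$ by
$$\eta_i\circ\Phi_j=c_i\qquad(i=j-1,\ j,\ j+1).$$
Then $\Phi_j-\mathrm{id}$ is periodic. We call $M$ a *clock bound* if $|t\circ\Phi_j-t|\le M$ for all edges $j$.

**Lemma 3.** *Fix a system with clock bound $M$, a finite set $Z'\supset Z$ of rational boundary points, and an integer $L$. If a marked polygon $(P',Z')$ is near enough to $K$, its list $(e_j)$ has potentials $\ell_j$ with the following properties.*

(a) *At each point, $(d\ell_j)$ is a cut of $(dc_j)$. For $i<j\le i+L$ in one block, $\nabla\ell_i\times\nabla\ell_j$ is a nonnegative combination of the $V_{ab}$ of close pairs.*

(b) *$M$ is a clock bound for $(\ell_j)$.*

(c) *At each end of each block, the $L$ terms nearest that end have the form $\ell_j=e_j\circ\Phi$ for a single map $\Phi$.*

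(d) *Suppose $Z'=Z$. There is $d_0>0$, independent of $P'$, such that the potentials along an arc of length $d_0$ at either end of a block are linear combinations of the three old potentials at that end.*

*Proof.* If $P'$ is near $K$, it contains $P$ and its edges are short. Add its vertices to $P$ one at a time, taking convex hulls. When $q$ is added, each new edge $[w,q]$ supports the previous polygon at a vertex $w$. Its covector is therefore a nonnegative combination of two consecutive terms at $w$. If $w\in Z$, use the edge and the copy of $\zeta_w$ on the side of $q$. Give the new edge the same combination of potentials, and delete the edges that have disappeared. This is a cut.

Add the vertices in this order:

1. for each edge $j$ of $P$, a vertex $q_j$ of $P'$ near the point given by snugness, which we may take outside $Z'$;
2. the points of $Z'\setminus Z$;
3. the $L$-th vertex from each end of each new block;
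4. all remaining vertices.

Finally, insert the copies of $\zeta_p$ for $p\in Z'\setminus Z$, as combinations of the two edges at $p$.

The two edges at $q_j$ always have support in $\{j-1,j,j+1\}$. So all terms between $q_j$ and $q_{j+1}$ have support in $\{j-1,\dots,j+2\}$. Any $L+1$ consecutive terms of a new block pass at most one $q_j$. Their supports thus lie among five consecutive terms of an old block, which gives (a). Between a point of $Z$ and the nearest $q_j$, only the three end terms are used, which gives (d). After stage 3, each block end is joined by an edge to its $L$-th vertex. The map $\Phi$ of that edge gives (c).

For (b), fix $x$ and put $\tau_E=t(\Phi_Ex)-t(x)$ for each edge $E$. If $w$ is an endpoint of $E$, the point $\pi_w=\Phi_E(x)-\tau_E\hat w$ depends only on the two potentials at $w$. (At a point of $Z$, treat the two sides separately.) It does not change as long as $w$ remains a vertex. For $E=[w,w']$ we have
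$$\pi_w-\pi_{w'}=\tau_E(\hat w'-\hat w).$$
Suppose adding $q$ replaces the edges $E_1,\dots,E_k$ from $w$ to $w'$. By convexity, their edge vectors are $\alpha_i(q-w)+\beta_i(w'-q)$, with $\alpha_i,\beta_i\ge0$ and $\sum\alpha_i=\sum\beta_i=1$. Computing $\pi_w-\pi_{w'}$ in two ways gives
$$\tau_{[w,q]}=\sum\alpha_i\tau_{E_i},\qquad\tau_{[q,w']}=\sum\beta_i\tau_{E_i}.$$
The other $\tau_E$ are unchanged, so the bound $M$ persists. ∎

### 3.2. Building a flow from walls

Fix a system. Let $(P',Z')$ be a snug marked polygon whose list is integer and has potentials $G_j$. Its *walls* are $S_j=G_j^{-1}(\mathbb Z)$. Choose open periodic sets $O_j\supset S_j$, and put $W_{ij}=\nabla G_i\times\nabla G_j$. Assume:

**(W1)** At each point, the $dG_j$ of the walls through that point are linearly independent.

**(W2)** At each point, the list $(\mathbf 1_{O_j}dG_j)$ is a cut of $(dc_j)$. The cross products of its close pairs are nonnegative combinations of the $V_{ab}$ of close pairs.

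A *double curve* is $S_i\cap S_j$ for a close pair. An *event* is a point of $S_i\cap S_j\cap S_k$ for a chain. There are finitely many events modulo $\mathbb Z^3$.

We also allow finitely many disjoint closed periodic sets $\mathcal T$, each with a *designated* close pair $(i,j)$. We require that $\mathcal T\subset O_i\cap O_j$, that $W_{ij}\ne0$ on $\mathcal T$, and that no wall with index strictly between $i$ and $j$ meets $\mathcal T$.

**Lemma 4.** *Let $B'$ be a periodic union of sufficiently small open balls about the events. There is a refinement $(P',Z',c'_j,X',B')$ such that:*

(a) *$|c'_j-G_j|\le1$;*

(b) *for each chain, $dc'_i\wedge dc'_j\wedge dc'_k$ vanishes outside the balls about the events of that chain;*

(c) *on each $\mathcal T$, the field $X'$ is a nonnegative combination of the designated $W_{ij}$ and of those $W_{ab}$ whose double curves meet $\mathcal T$.*

*Proof.* At an event, $W_{ij}$ and $W_{jk}$ are independent. Outside $B$ both would be multiples of $X$. So all events lie in $B$, and we may assume $B'\subset B$.

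Near each $x\in\mathbb T^3$, define a field $X_x$ by the first applicable rule, normalized so that $dt(X_x)=1$:

* $W_{ij}$, if $x$ is an event of the chain $(i,j,k)$;
* $W_{ab}$, if $x$ lies on the double curve of $(a,b)$;
* the designated $W_{ij}$, if $x\in\mathcal T$;
* $X$, otherwise.

The pair in the second rule is unique, since at most three walls pass through $x$ and $x$ is not an event. By the sign rule and (W2), $dG_l(X_x)\ge0$ near $x$ for every wall $S_l$ through $x$. Also $X_x=X$ outside $B$.

Choose a neighbourhood $N_x$ on which these statements hold, and whose closure meets only those walls and sets $\mathcal T$ that contain $x$. If $x$ is an event, take $N_x$ inside its ball. Pass to a finite subcover, and glue the fields by a partition of unity. The result $X'$ equals $X$ outside $B$ and satisfies (c).

Put $c'_j=\sigma\circ G_j$. Here $\sigma$ is smooth and nondecreasing, with $\sigma(0)=0$ and $\sigma(s+1)=\sigma(s)+1$. Take $\sigma'$ supported so near $\mathbb Z$ that the support of $dc'_j$ lies in $O_j$, and meets a chosen $N_x$ only if $x\in S_j$. Then (a) and (b) hold, $(dc'_j)$ is convex, and $dc'_j(X')\ge0$. Cross products of close pairs lie in $\mathcal C$ by (W2).

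Finally, suppose $dc'_a\wedge dc'_b\ne0$ at $y\notin B'$ for a close pair. Every chosen $N_x$ containing $y$ then falls under the second rule, with this pair. So $X'(y)$ is parallel to $W_{ab}(y)$, as condition 3 requires. ∎

### 3.3. Choosing levels

In both applications, the $G_j$ depend on a large integer $N$, and smoothly on a vector $b=(b_j)$ in a fixed box. Their covectors are fixed.

**Lemma 5.** *Suppose (W2) always holds and the matrix $(\partial G_j/\partial b_l)$ is everywhere invertible. Fix $C$, indices $i\ne k$, and potentials $u_i,u_k$ for integer covectors. For all $b$ outside a set of measure $O(1/N)$, condition (W1) holds, and the set*
$$\{\|u_i-b_i\|\le C/N,\ \|u_k-b_k\|\le C/N\}$$
*misses every double curve whose potentials do not depend on $(b_i,b_k)$.*

*Proof.* Parametric transversality gives (W1) for almost every $b$. By Lemma 1, each double curve then has length in $\mathbb T^3$ bounded in terms of its two covectors and $R$. Its image in $\mathbb T^2$ under $(u_i,u_k)$ has bounded length, so the $C/N$-neighbourhood of that image has area $O(1/N)$. Apply Fubini's theorem. ∎

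## 4. Rational boundary points

A system has *$\gamma$-tight ends* if, for the three potentials $c,c',c''$ at either end of any block, the open set $\{dc\wedge dc'\wedge dc''\neq0\}$ is $\gamma$-tight.

**Proposition 6.** *For every $M$ there is $M_1$ with the following property. Given a system with clock bound $M$, a number $\gamma>0$, and a finite set $Z'\supset Z$ of rational boundary points, there is a refinement with marked set $Z'$, clock bound $M_1$, and $\gamma$-tight ends.*

It is essential that $M_1$ does not depend on $Z'$. We achieve this by using the same model at every block end.

*Proof.* **Step 1: the model.** Put $H=10(M+1)$. Use coordinates $(y,u,t)$, and consider the parabola $u=y^2$ in the plane $t=1$. For a large $n$, put $y_k=1+(k-1)/n$ for $k\ge1$.

Let $z_0=0$. Choose rational points $z_1,\dots,z_{n+5}$ above the parabola, with $z_1$ on the line $u=y$. Take them so near the points $(y_k,y_k^2)$ that they remain in strictly convex position with intermediate points of the parabola. Put
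$$\eta_0=u,\qquad\eta_1=u-y,\qquad\eta_k=t+A_ky+B_ku\quad(2\le k\le n+5),$$
where $\eta_k$ vanishes at $z_{k-1}$ and $z_k$.

Let $\omega=Eu-(E+1)y$, with the integer $E$ so large that the line $\omega=0$ crosses the edge $[z_1,z_2]$ near $z_1$. Let $w$ be the point where $\omega=\eta_n=0$. Put $\lambda_k=-\eta_k(\hat w)\ge0$ for $2\le k\le n$, and $\lambda_k=0$ for $k>n$.

For large $n$, the point $w$ is near $(4/3,4/3)$, and for $k\le n$ the number $\lambda_k$ is uniformly near $(2-y_k)(3y_k-2)/(3y_k^2)$. We can therefore arrange that
$$\lambda_2,\dots,\lambda_5\ge\tfrac14,\qquad|\lambda_k-\lambda_{k'}|\le\frac1{100H}\quad\text{for }k,k'\ge2,\ |k-k'|\le4.\tag{2}$$

Choose $\mu>0$ so small that $\omega$ and the $\eta_k-\mu\lambda_k\omega$ still define a convex polygonal arc whose vertices, other than $z_0$, lie above the parabola. Choose an integer $T\ge10H/\mu$ such that all $TA_k$ and $TB_k$ are integers. For large $N$ there is a smooth $T$-periodic function $\beta$ with
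$$\beta'\ge-\mu,\qquad|\beta|\le2H,\qquad\beta(s)=Ns\ \text{ for }|s|\le H/N.$$
Apart from $N$, all these choices depend only on $M$.

**Step 2: placing the model.** Fix one side of a point $p\in Z'$, and count indices away from $p$. The sign rule is unaffected by the direction of counting.

Choose an integer covector $Y_0$ that vanishes at $p$, is independent of $\zeta_p$, and is positive along $\partial K$ on this side near $p$. Near $p$, the boundary has equation $\zeta_p=cY_0^2+o(Y_0^2)$ with $c>0$. For a large integer $m$, put
$$Y=mY_0,\qquad U=\lfloor Tm^2/c\rfloor\zeta_p,\qquad y=TY,\qquad u=TU.$$
As $m\to\infty$, the curve $\partial K$ converges in these coordinates to the parabola, and the model shrinks to $p$. The covectors $U$, $U-Y$ and $\eta_k$ for $k\ge2$ are integer.

Do this on both sides of every point of $Z'$. Complete the models to a snug rational polygon $P'$ near $K$, whose next two vertices after each model are near the model positions $(y_k,y_k^2)$ for $k=n+6,n+7$.

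Let $P^0$ be obtained from $P'$ by replacing, at each end, $\eta_1$ by $\omega$ and $\eta_k$ by $\eta_k-\mu\lambda_k\omega$. Apply Lemma 3 to $P^0$ with $L=n+100$. At each end, use the map $\Phi$ of part (c) to define
$$G_0=U\circ\Phi-b_0,\qquad G_1=(U-Y)\circ\Phi-b_1,\qquad h=T\big((E+1)G_1-G_0\big),$$
$$G_k=\eta_k\circ\Phi+\lambda_k\beta(h)-b_k\qquad(2\le k\le n+5).$$
Note that $h-\omega\circ\Phi$ is constant. For all remaining indices, put $G_j=m_j\ell_j-b_j$, where $m_j$ is large and makes the covector integer. All $b_j$ lie in $[0,1]$.

We check (W2), with $O_j=\mathbb R^3$. For $\theta\ge-\mu$, the covectors $\omega$ and $\eta_k+\theta\lambda_k\omega$ define, with the remaining edges, a convex polygon containing $P^0$. Indeed, the linear map
$$x\mapsto x+(\theta+\mu)\,\omega(x)\,\hat w$$
preserves $\omega$ and $\eta_n$. It carries edges $2,\dots,n-1$ of $P^0$ to the new edges, moving their vertices towards $w$.

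Adding these new vertices, as in Lemma 3, is a cut involving only the first $n+2$ terms. Replacing $\omega$ by $\eta_1=(\omega+\eta_0)/(E+1)$ is another cut. Take $\theta=\beta'(h)$ and pull back by $d\Phi$. Lemma 3(a) now gives (W2). The matrix $(\partial G_j/\partial b_l)$ is triangular with diagonal entries $-1$.

**Step 3: tubes.** Consider a component of $S_0\cap S_1$, and subtract integers so that $G_0=G_1=0$ on it. Put $s_0=NTG_0$ and $s_1=Nh$. Its *tube* is $\{|s_0|,|s_1|\le H\}$. With $\varphi=t\circ\Phi$, on the tube we have
$$G_k\equiv\varphi+\lambda_ks_1+N^{-1}L_k(s_0,s_1)-b_k'\pmod 1.\tag{3}$$
Here $L_k$ is a fixed linear form and $b'_k=b_k-TA_k(b_0-b_1)-TB_kb_0$.

Restrict $b$ to a small closed box on which $\|b'_k-k/10\|\le1/100$ for $2\le k\le n+5$, and on which the walls $S_0,S_1$ of all the ends jointly satisfy (W1). For large $N$ the tubes are then disjoint, $W_{01}\ne0$ on them, and their time slices have diameter less than $\gamma$ by Lemma 1.

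By (2) and (3), two close walls with indices in $[2,n+5]$ do not meet in the tube. Every other close pair that avoids the indices $0,1$ has potentials independent of $(b_0,b_1)$. By Lemma 5 we can thus choose $N$ and $b$ so that (W1) holds and the only double curves meeting a tube are of type $(0,k)$ or $(1,k)$, with $k\le5$. In particular, every event in the tube lies on its axis $s_0=s_1=0$.

**Step 4: tightness.** On the tube, the vectors of all these pairs satisfy
$$|ds_0|\le5\,d\varphi,\qquad|ds_1|\le5\,d\varphi.\tag{4}$$
On $W_{01}$, we have $ds_0=ds_1=0$ and $d\varphi=dG_2\ge0$. For $k\ge2$, the sign rule gives $ds_0=0$ and $ds_1\le0$ on $W_{0k}$, and $ds_1=-ds_0\le0$ on $W_{1k}$. In both cases $dG_k=0$, so (4) follows from (2) and (3).

Apply Lemma 4 to the tubes, with designated pair $(0,1)$. Choose the balls so that only those centred on an axis meet a tube, and so that $|s_0|,|s_1|\le1$ on these. Then $X'$ satisfies (4).

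In unit time, $\varphi$ changes by at most $1+2M$. Measuring from the last visit to a ball, a path through one of these balls therefore satisfies
$$|s_0|,|s_1|\le1+5(1+2M)<H$$
for a unit of time, and likewise backwards. So it stays in the tube. These balls are $\gamma$-tight, and Lemma 4(b) shows that the ends are $\gamma$-tight.

**Step 5: the clock bound.** On the first $n+6$ edges at an end, $t$ is a combination of three consecutive covectors with coefficients bounded in terms of the model. With the model's normalization, the new potentials differ from the $\eta_k\circ\Phi$ by amounts bounded in terms of the model. This gives a bound depending only on $M$. On all other edges, $|c'_j/m_j-\ell_j|\le2/m_j$ gives the bound $M+1$ if the $m_j$ are large. ∎

## 5. The main step

**Proposition 7.** *For every $M$ there is $q=q(K,M)$ with the following property. Suppose a system has clock bound $M$ and $\gamma$-tight ends, and $Z$ contains every rational point of $\partial K$ with denominator at most $q$. Then the system has a refinement in which $\mathbb R^3$ is $\gamma$-tight and the polygon is as near $K$ as we wish.*

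Proposition 2 follows. Given a system with clock bound $M$, apply Proposition 6 with $Z'$ containing all rational boundary points of denominator at most $q(K,M_1)$. Then apply Proposition 7.

*Proof.* The constants $a,C_0,C,\kappa,A,r,s$ below depend only on $K$. The number $\varepsilon>0$ will depend only on $K$ and $M$. After that we take $\delta$ small, and then $N$ large.

**Step 1: a regular polygon.** Divide each component of $\partial K\setminus Z$ into arcs of equal turning angle, between $\delta$ and $2\delta$. Move each division point outside $Z$ inward by $a\delta^2$, and then by $o(\delta^2)$ to a rational point. Call the resulting polygon $P^0$. Normalize its edge covectors $e_j$ to be $\varepsilon\delta^{-2}$ times signed distance. Let $w_j$ be the vertex between edges $j$ and $j+1$.

Near any vertex, rescale the tangent direction by $\delta^{-1}$ and the normal direction by $\delta^{-2}$. As $\delta\to0$, the boundary and its division points approach a compact family of parabolas with equally spaced points. (At a point of $Z$, the spacing may differ on the two sides.) For small fixed $a$, the polygon $P^0$ is therefore snug, and remains so under uniformly small perturbations in these coordinates.

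Apply Lemma 3 with $Z'=Z$ and $L=100$. Let $\ell_j$ be the new potentials, and let $\Phi_j$ be the maps they define. Call an index *good* if its edge is at least $d_0/2$ from both ends of its block. If $Z=\emptyset$, all indices are good. Put
$$|x|_j=\max\big(|e_{j-1}(x)|,|e_j(x)|,|e_{j+1}(x)|\big).$$
This norm is comparable to $\varepsilon$ times the Euclidean norm in the rescaled homogeneous coordinates at $w_j$. By compactness, for good $j$ and for $i\ne k$ within $30$ of $j$,
$$|x|_i\le C_0|x|_j,\qquad|\hat w_i|_j\le C_0\varepsilon,\qquad|x|_j\le C_0\big(|e_i(x)|+|e_k(x)|+\varepsilon|t(x)|\big).\tag{5}$$
Both $e_i$ and $e_{i+1}$ annihilate $\Phi_{i+1}-\Phi_i$. This difference is thus a multiple of $\hat w_i$, by a factor of size at most $2M$. Hence
$$|\Phi_i-\Phi_j|_j\le CM\varepsilon\qquad(|i-j|\le30).\tag{6}$$

Fix $\kappa<1/10$ with $12\kappa C_0^2\le1$. Take it so small that changing each good $e_j$ by at most $3\kappa$, in the norm dual to $|\cdot|_j$, leaves a snug marked polygon.

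**Step 2: integer covectors.** We use the transference theorem [Ca]. In a three-dimensional normed space, the covering radius of the dual lattice, in the dual norm, is at most an absolute constant divided by the length of the shortest nonzero lattice vector.

Let $A$ be large. Suppose $x=(z,n)\in\mathbb Z^3\setminus\{0\}$ satisfies $|x|_j\le A$ for a good $j$. Then
$$|n|\le q:=CA/\varepsilon,\qquad|z-nw_j|\le Cq\delta.$$
For small $\delta$, this forces $n\ne0$ and puts the rational point $z/n$ within $Cq\delta$ of $w_j$. But the points of denominator at most $q$ form a discrete set that meets $\partial K$ only in $Z$, and good vertices stay away from $Z$. So no such $x$ exists when $\delta$ is small.

We can therefore choose, for each good $j$, an integer covector $\eta_j$ within $\kappa/4$ of $\kappa e_{j-1}+e_j+\kappa e_{j+1}$ in the dual norm. For the other indices, choose $m_j>0$ with $\eta_j=m_je_j$ integer. These covectors define a snug polygon $P'$, which tends to $K$ as $\delta\to0$.

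**Step 3: no four neighbouring walls come close.** We claim that there are $r>0$ and potentials $f_j=\eta_j+\psi_j$, for good $j$, with $d\psi_j$ of dual norm at most $\kappa/4$, such that:

$(*)$ At no point is $\|f_i\|\le r$ for four good indices $i$ in an interval of length $20$.

For each good $j$, take a maximal $1$-separated set in $(\mathbb T^3,|\cdot|_j)$. Take a partition of unity $(\chi_{j,\nu})_\nu$ supported in the balls of radius $2$ about its points, with bounded overlap and bounded derivatives. Put $\psi_j=\sum_\nu a_{j,\nu}\chi_{j,\nu}$, where the coefficients are independent and uniform in $[0,\kappa/C]$. At any given point, the values $f_j \bmod 1$ are independent and have bounded densities.

Fix four indices, and one of the unit balls belonging to the smallest index. Cover this ball by $Cr^{-3}$ balls of radius $r$. By (5), the four functions are $C$-Lipschitz. The probability that they violate $(*)$ in the ball is thus at most $Cr^{-3}r^4=Cr$.

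Each such bad outcome involves boundedly many coefficients, and each coefficient is involved in boundedly many bad outcomes. The Lovász local lemma [EL] says that outcomes of probability at most $p$, each independent of all but $d\ge1$ of the others, can all be avoided if $4pd\le1$. This proves the claim, with a small $r$ independent of $\varepsilon$ and $\delta$.

For $b_j\in[0,r/100]$, put $g_j=f_j\circ\Phi_j-b_j$ if $j$ is good, and $g_j=m_j\ell_j-b_j$ otherwise. By (1), $(dg_j)$ is a cut of $(d\ell_j)$. By (6), for small $\varepsilon$,
$$|g_i-f_i\circ\Phi_j|\le r/50\qquad(i,j\text{ good},\ |i-j|\le20).\tag{7}$$
Restrict $b$ to a small closed box on which the walls of the $g_j$ satisfy (W1).

**Step 4: bending the walls.** Call a chain $(i,j,k)$ *deep* if all indices within $12$ of $j$ are good. Take a smooth $1$-periodic $\chi:\mathbb R\to[0,1]$ that equals $1$ where $\|\cdot\|\le r/4$ and $0$ where $\|\cdot\|\ge r/2$. For a deep chain, put
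$$\chi_{ijk}=\big(\chi(f_i)\chi(f_j)\chi(f_k)\big)\circ\Phi_j.$$
By $(*)$ and (7), on its support we have
$$\|g_i\|,\|g_j\|,\|g_k\|\le0.52\,r,\qquad\|g_l\|\ge0.98\,r\ \text{ for all other }l\text{ with }|l-j|\le12.\tag{8}$$
So two different deep chains whose supports meet have middle indices more than $8$ apart.

The form $d\chi_{ijk}$ is a combination of $d\ell_{j-1},d\ell_j,d\ell_{j+1}$ with coefficients of size at most $C/r$. Choose $s\le r/100$ with $2sC/r\le\kappa/4$. For large $N$, take a smooth $1$-periodic $\beta$ that is nondecreasing on $[-r,r]$ and satisfies
$$|\beta|\le s,\qquad\beta(v)=Nv\ \text{ for }|v|\le s/(2N).$$
Define
$$G_j=g_j+\sum_{(i,j,k)\text{ deep}}\chi_{ijk}\big(\beta(g_i)+\beta(g_k)\big).$$
At most one summand is nonzero at any point, so $|G_j-g_j|\le2s$. Let $O_j=\{\|G_j\|<r/2\}$ for good $j$, and $O_j=\mathbb R^3$ otherwise.

We check (W2). For good $j$, the form
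$$dg_j+\sum\big(\beta(g_i)+\beta(g_k)\big)\,d\chi_{ijk}$$
is a combination of $d\ell_{j-1},d\ell_j,d\ell_{j+1}$ with coefficients within $3\kappa/4$ of $(\kappa,1,\kappa)$. Together with the other $dg_j$, these forms are a cut by (1).

On the support of $\chi_{ijk}$, we obtain $dG_j$ by further adding nonnegative multiples of $dg_i$ and $dg_k$. By (8), the point lies outside $O_l$ for every other $l$ between $i$ and $k$. Those terms may therefore be deleted first, and the addition is then a cut too. All supports stay within $5$ indices, so Lemma 3(a) gives (W2).

At each point, a modified $G_j$ involves only $b_j$ and the levels of two unmodified potentials. Hence $(\partial G_j/\partial b_l)$ is invertible.

**Step 5: tubes.** Let $x$ be an event of a deep chain $(i,j,k)$. By (7), $\chi_{ijk}=1$ near $x$. So $g_i,g_k$, and then $g_j$, are integers at $x$. Subtract these integers, and define
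$$\mathcal T_x=\{|g_i|,|g_k|\le s/(2N),\ |t-t(x)|\le2\}.$$
By Lemma 1, its time slices have diameter less than $\gamma$ for large $N$.

For $y\in\mathcal T_x$, put $\Delta=\Phi_j(y)-\Phi_j(x)$. Then $|t(\Delta)|\le2+2M$. By (6), $f_i$ and $f_k$ change by at most $C(M\varepsilon+1/N)$ between $\Phi_j(x)$ and $\Phi_j(y)$. These changes differ from $e_i(\Delta)$ and $e_k(\Delta)$ by at most $3\kappa C_0|\Delta|_j$. So (5) and the choice of $\kappa$ give
$$|\Delta|_j\le C\big((M+1)\varepsilon+1/N\big).$$
We now fix $\varepsilon$, depending only on $K$ and $M$, so small that for large $N$
$$|g_j|\le s/10\quad\text{on }\mathcal T_x.\tag{9}$$

It follows that $\chi_{ijk}=1$ near $\mathcal T_x$ and that $\mathcal T_x\subset O_i\cap O_j\cap O_k$. On the tube,
$$G_i=g_i,\qquad G_k=g_k,\qquad G_j=g_j+N(g_i+g_k).$$
In particular $W_{ij}\ne0$ there for large $N$.

By (8), no other wall with index within $12$ of $j$ meets the tube. A double curve with both indices more than $8$ from $j$ does not depend on $(b_i,b_k)$. By Lemma 5, we can choose $N$ and $b$ so that (W1) holds and every double curve meeting $\mathcal T_x$ has both indices in $\{i,j,k\}$.

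Along the curve $g_i=g_k=0$, the function $g_j$ is monotone by the sign rule, and has a simple zero at $x$. So $x$ is the only event in $\mathcal T_x$. Together with (9), this also shows that different tubes of one chain are disjoint. Tubes of different chains are disjoint for large $N$, by (8) and because no four walls of the $g_l$ meet.

**Step 6: tightness.** Apply Lemma 4 to these tubes, with designated pair $(i,j)$. By the sign rule, on $\mathcal T_x$ we have
$$dg_i(X')\ge0,\qquad dg_k(X')\ge0,\qquad dG_j(X')\le0.$$
Choose the balls so small that only the one about $x$ meets $\mathcal T_x$, and so that $N|g_i|,N|g_k|,|G_j|\le s/10$ on it.

Follow a path forwards from this ball. While it remains in the tube, comparison with its last visit to the ball, together with (9), gives
$$Ng_i\ge-s/10,\qquad Ng_k\ge-s/10,\qquad Ng_i+Ng_k=G_j-g_j\le s/5.$$
Thus $N|g_i|,N|g_k|\le3s/10<s/2$, and the path cannot leave the tube within unit time. The same argument works backwards. So the ball is $\gamma$-tight.

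Finally, consider an event of a chain that is not deep. For small $\delta$, Lemma 3(d) shows that its three potentials are functions of the three old potentials at one block end. By (W1), those old potentials have independent differentials at the event. Since the old ends are $\gamma$-tight, a small ball about the event is $\gamma$-tight.

Hence $B'$ is $\gamma$-tight, and so is $\mathbb R^3$. ∎

This completes the proof of sufficiency in Theorem A.

## 6. Proof of Theorem B

Replacing $F$ by a power composed with an integer translation, we may assume that the rational boundary point is $0$. If there are two supporting lines at $0$, there is one of rational slope. So suppose, for a contradiction, that the only supporting line is $\ker\psi$, where $\psi\le0$ on $\rho(F)$ and $\psi$ is injective on $\mathbb Z^2$.

For every $g\in\mathbb Z^2$ with $\psi(g)<0$, the point $g/n$ is then interior to $\rho(F)$ for large $n$. Interior rational points are realized by periodic orbits [Fr], so there is $z$ with $F^n(z)=z+g$.

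We use maximal isotopies [BCL] and Le Calvez's transverse foliations [LC]. They provide a $\mathbb Z^2$-equivariant isotopy from the identity to $F$, and a $\mathbb Z^2$-invariant oriented foliation on the complement $D$ of the isotopy's fixed set. Each trajectory in $D$ is homotopic in $D$, with fixed endpoints, to a positively transverse path.

On the universal cover $\tilde D$ of a component of $D$, each leaf $\phi$ is a proper line bounding two closed half-planes: a *backward* one $\phi^-$ and a *forward* one $\phi^+$. Positively transverse paths cross $\phi$ only from $\phi^-$ to $\phi^+$. The lifted map satisfies $\tilde F(\phi^+)\subset\operatorname{int}\phi^+$.

The periodic point above gives a positively transverse path $\gamma_g$ with $\gamma_g(k)=F^k(z)$ and $\gamma_g(s+n)=\gamma_g(s)+g$. Fix $a\in\mathbb Z^2$ with $\psi(a)<0$, and put $\Gamma=\gamma_a$. We work in the component of $D$ containing $\Gamma$. It is $\mathbb Z^2$-invariant, since all translates of $\gamma_g$ meet $\Gamma$ when $g$ is not parallel to $a$. Fix a lift $\tilde\Gamma$, which is a proper line, and let $T_a$ be the lift of translation by $a$ that preserves it.

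**Step 1: finitely many marked leaves.** Consider the closed set of $z\in\tilde D$ such that $z$ and $\tilde Fz$ are not in the same component of $\tilde D\setminus\tilde\Gamma$. Their isotopy trajectories meet $\tilde\Gamma$, so this set is compact modulo $T_a$.

For each such $z$, a transverse path from $z$ to $\tilde Fz$ meets $\tilde\Gamma$ on some leaf $\phi$. Then $\tilde F^{-1}z\in\operatorname{int}\phi^-$ and $\tilde F^2z\in\operatorname{int}\phi^+$, which is an open condition on $z$.

By compactness, there are leaves $(\phi_i)_{i\in\mathbb Z}$ meeting $\tilde\Gamma$ in order, with $T_a\phi_i=\phi_{i+N}$ for some $N$, that have the following property. If a lift $\tilde\gamma_g$ has $\tilde\gamma_g(0)$ and $\tilde\gamma_g(n)$ on opposite sides of $\tilde\Gamma$, then $\tilde\gamma_g([-1,n+1])$ meets some $\phi_i$.

**Step 2: two levels on one leaf.** Put $\sigma=|\psi(a)|/(10N)$. Choose a finite union $H\subset\mathbb Z^2$ of cosets of $\mathbb Za$ such that $\psi(H)$ has gaps at most $\sigma$.

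Choose a long $g\in\mathbb Z^2$ with $-\sigma/10<\psi(g)<0$. Such vectors exist in both directions along $\ker\psi$. Translate $\gamma_g$ so that, for all $h\in H$, the endpoints of $\gamma_g|_{[0,n]}+h$ are far from $\Gamma$ and on opposite sides of it. By additivity of algebraic intersection numbers, this arc has a lift $\alpha_h$ that crosses $\tilde\Gamma$ in the same direction.

Step 1 assigns to $\alpha_h$ a marked leaf $\phi_{i(h)}$. Make these choices equivariantly, so that $i(h+a)=i(h)+N$. There are $h_1,h_2\in H$ with
$$i(h_1)=i(h_2),\qquad\psi(h_2-h_1)>2\sigma.\tag{10}$$
Otherwise $\psi(H)$ would be covered, modulo $\psi(a)$, by $N$ intervals of length $2\sigma$. That would give $|\psi(a)|\le3N\sigma$, which is false.

**Step 3: the leaves are bounded.** Follow $\gamma_g+h_2$ from its marked leaf to the parameter marked for $h_1$, five periods later. This transverse path joins a leaf to its translate by $h_2-h_1+5g$. Sliding its endpoint along that leaf gives a positively transverse loop on the torus whose class has $\psi>0$. All classes with $\psi<0$ also occur. So there are finitely many positively transverse loops whose classes positively span $\mathbb R^2$.

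The lift of a positively transverse loop of class $v$ lies in a strip parallel to $v$. By the signs of intersections, a leaf can cross this strip, or any integer translate of it, in only one direction. Hence $\det(v,z'-z)$ is bounded on one side whenever $z'$ follows $z$ on a leaf, and the side is the same for every $v$. It follows that the leaves in $\mathbb R^2$ have uniformly bounded diameter.

Now repeat Step 2 with vectors $g$ and $g'$ that cross $\Gamma$ in opposite directions. Write $\alpha_h,i(h)$ and $\alpha'_h,i'(h)$ for the resulting data. Take $g,g'$ so long that the end leaves of all these arcs miss $\tilde\Gamma$. Each arc then meets its marked leaf in its interior.

Choose $h_1,h_2$ as in (10). The function $i'$ is unbounded above and below, so there are $h_1',h_2'\in H$, consecutive in the order given by $\psi$, with
$$i'(h'_2)\le i(h_2)=i(h_1)\le i'(h'_1).\tag{11}$$
Since $|\psi(h_1'-h_2')|\le\sigma$, the vector
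$$d=(h_1'-h_2'+g')+(h_2-h_1+g)$$
satisfies $\psi(d)>0$.

**Step 4: switching between arcs.** For half-planes bounded by leaves, write $A\to_nB$ if $\tilde F^n(A)$ meets $B$. The following is the forcing argument of [LT].

> Let $A,A'$ be backward and $B,B'$ forward half-planes, all four disjoint. Suppose a path from $A$ to $B$ avoiding $A'\cup B'$ has odd intersection number with a path from $A'$ to $B'$ avoiding $A\cup B$. If $A\to_nB$ and $A'\to_mB'$, then $A\to_{n+m}B'$.

Indeed, otherwise $\tilde F^n(A)\cup B$ and $A'\cup\tilde F^{-m}(B')$ would be disjoint path-connected sets containing $A\cup B$ and $A'\cup B'$. They would contain disjoint paths of the stated kind. But the parity of the intersection number does not depend on the paths, because the complement of two disjoint half-planes is simply connected.

For a transverse arc $\alpha$, let $\alpha^-$ be the backward half-plane of its first leaf, and $\alpha^+$ the forward half-plane of its last leaf.

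**Claim.** *Let $\alpha,\alpha'$ be two of our arcs that cross $\tilde\Gamma$ in opposite directions, with marked indices $i\le i'$. Let $\alpha''$ be the next period of the trajectory containing $\alpha'$. There is $L$ such that every backward half-plane $A\subset\alpha^-$ with $A\to_n\alpha^+$ satisfies*
$$A\subset\alpha''^-\qquad\text{and}\qquad A\to_{n+L}\alpha''^+.$$

The inclusion follows from $\alpha^-\subset\phi_i^-\subset\phi_{i'}^-\subset\alpha''^-$.

Since leaves are bounded, there is a long subarc $\lambda$ of $\tilde\Gamma$, with integer endpoint parameters, such that $\lambda^\pm$ are disjoint from $\alpha$, $\alpha'$ and their four half-planes. The arc $\alpha$ has odd intersection number with $\lambda$. Forcing therefore gives $A\to_{n+m}\lambda^+$, where $m$ is the duration of $\lambda$.

The lines $\tilde\Gamma$ and $\phi_{i'}$ cut the plane into four quadrants. The sets $A$ and $\alpha'^-$ lie in the two different backward quadrants. The set $\alpha''^+$ lies in the forward quadrant on the same side of $\tilde\Gamma$ as $A$. Join $A$ to the crossing point within its quadrant, and continue along $\tilde\Gamma$ to $\lambda^+$. Join $\alpha'^-$ to $\alpha''^+$ through the crossing point, within their two quadrants and avoiding $\lambda^+$. These paths cross once. The trajectory of $\alpha'$ goes from $\alpha'^-$ to $\alpha''^+$ in two periods, so a second application of forcing proves the claim.

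**Step 5: the contradiction.** Start with $A=\alpha_{h_1}^-$. By (11), the claim lets us switch from $\alpha_{h_1}$ to $\alpha'_{h'_1}$. The next period of that trajectory is the image of $\alpha'_{h'_2}$ under a lift of translation by $h_1'-h_2'+g'$.

By (11) again, we can switch to the corresponding image of $\alpha_{h_2}$. Its next period is the image of $\alpha_{h_1}$ under a lift of translation by $d$.

Repeat this cycle $k$ times. We obtain an orbit segment of length at most $Ck$ that starts in $A$ and ends in a forward half-plane whose boundary projects to a fixed leaf translated by $kd$. Its isotopy trajectory crosses both boundary leaves, and these are bounded in $\mathbb R^2$. So there are $z_k$ and $0<m_k\le Ck$ with
$$F^{m_k}(z_k)-z_k=kd+O(1).$$
Thus $\rho(F)$ contains a positive multiple of $d$, contradicting $\psi\le0$ on $\rho(F)$. This proves Theorem B, and with it the necessity in Theorem A. ∎
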